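\documentclass[11pt,a4paper]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[pdfborder={0 0 0}]{hyperref}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\minvol}{minvol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}
\newtheorem{question}[lem]{Question}
\newtheorem{exa}[lem]{Example}
\newtheorem{rem}[lem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\wv}[2]{\|#1\|_{(#2)}}
\newcommand{\swv}[2]{\|#1\|_{(#2)}^{\infty}}
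\newcommand{\rt}{\rho^{(2)}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\od}{\mathrm{odd}}

\title{Weightless simplicial volume and $L^2$-torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{57Q10, 53C23, 46L10, 20E26}
\keywords{simplicial volume, $L^2$-torsion, minimal volume, approximation}

\begin{document}

\begin{abstract}
  We bound the $L^2$-torsion of $L^2$-acyclic closed manifolds linearly
  by stable and parametrised weightless simplicial volumes. For aspherical
  manifolds with sofic fundamental group, this gives a linear bound in
  terms of the minimal volume, and it proves L\"uck's vanishing conjecture
  for $L^2$-torsion when the minimal volume is zero or there is an amenable
  cover of small multiplicity. We also show that the stable weightless
  $\Q$-simplicial volume bounds the error in the approximation conjectures
  for determinants, regulators, analytic torsion, and torsion in homology.
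\end{abstract}
\maketitle

\section{Introduction}

A manifold that has a fundamental cycle with few simplices has little
homology. This observation of Gromov~\cite[p.~305ff]{gromovmetric} makes
the integral versions of simplicial volume upper bounds for $L^2$-Betti
numbers and homology gradients~\cite{schmidt,FLPS}. Only the number of
simplices matters in this argument, which leads to the invariants studied
by L\"oh~\cite{loeh}. Throughout, manifolds are oriented, closed,
connected, smooth, and of dimension~$n\geq 1$.

\begin{defi}
  Let $R$ be a commutative ring with unit. The \emph{weightless
  $R$-simplicial volume}~$\wv MR$ is the least number of singular simplices
  occurring in an $R$-fundamental cycle of~$M$. Its \emph{stable}
  version~$\swv MR$ is the infimum of~$\wv{M'}R/d$ over all~$d$ and all
  connected $d$-sheeted coverings~$M'\to M$.
\end{defi}

Betti numbers are only the first of the invariants that such volumes are
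expected to control. We consider three further questions:
\begin{enumerate}
  \renewcommand{\theenumi}{(\Alph{enumi})}
  \renewcommand{\labelenumi}{\theenumi}
\item\label{q:A} Do these volumes bound $L^2$-torsion?
\item\label{q:B} Do they control the convergence of torsion invariants along
  towers of finite coverings?
\item\label{q:C} Which coefficient rings are needed?
\end{enumerate}
All estimates will be expressed in terms of the constant
\[ c_n := 2^n\cdot\log(n+2). \]

\subsection{$L^2$-torsion}

Gromov asked whether aspherical manifolds with vanishing simplicial
volume have vanishing Euler characteristic~\cite[p.~232]{gromovggt}.
L\"uck conjectured that for such manifolds all $L^2$-Betti numbers and the
$L^2$-torsion~$\rt(M)$ of the universal covering
vanish~\cite[Conjecture~14.1]{lueckbook}.

Two principal sources of vanishing simplicial volume are vanishing minimal
volume and amenable open covers of multiplicity at most~$n$~\cite{vbc}.
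In both cases, Sauer proved the vanishing of the $L^2$-Betti
numbers~\cite{sauer} and, for residually finite groups, of torsion
homology growth~\cite{sauergrowth}. Vanishing of $L^2$-torsion is known
for aspherical manifolds with circle actions~\cite[Chapter~3]{lueckbook},
with infinite elementary amenable normal subgroups~\cite{wegner}, or with
amenable fundamental group~\cite{lithom}, and in
dimension~$3$ the conjecture follows from the computation of
L\"uck and Schick~\cite{lueckschick}.

Our answer to Question~\ref{q:A} is the following. The parametrised volume
and the determinant property are recalled in Section~\ref{sec:small}.

\begin{thm}\label{thm:torsion}
  Let $M$ be an $L^2$-acyclic $n$-manifold with fundamental
  group~$\Gamma$.
  \begin{enumerate}
  \item If $\Gamma$ is sofic, for instance residually finite, then
    \[ |\rt(M)| \leq 3c_n\cdot\swv M\Z. \]
  \item If $\alpha$ is a standard $\Gamma$-space with the determinant
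    property, then
    \[ |\rt(M)| \leq 3c_n\cdot\wv M{\alpha;\Z}. \]
  \end{enumerate}
\end{thm}

If the right hand side is zero, then $L^2$-acyclicity is automatic
(Remark~\ref{rem:betti}). Combining Theorem~\ref{thm:torsion} with the
estimates of Braun--Sauer~\cite{braunsauer} and
L\"oh--Moraschini--Sauer~\cite{LMS}, we obtain the torsion analogue of
Gromov's main inequality and of his vanishing theorem:

\begin{cor}\label{cor:volume}
  Let $M$ be an aspherical $n$-manifold with sofic fundamental group.
  \begin{enumerate}
  \item Suppose that $M$ is $L^2$-acyclic. If $g$ is a Riemannian metric for
    which all unit balls in the universal covering have volume at most~$V$,
    then
    \[ |\rt(M)| \leq C(n,V)\cdot\vol(M,g), \]
    where $C(n,V)$ depends only on $n$ and~$V$. In particular,
    $|\rt(M)|$ is at most a dimensional constant times~$\minvol(M)$.
  \item If $\minvol(M)=0$, or if $M$ has an amenable open cover of
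    multiplicity at most~$n$, then $M$ is $L^2$-acyclic and $\rt(M)=0$.
  \end{enumerate}
\end{cor}

The proof begins in the same way as the known homology
bounds~\cite{schmidt,FLPS,sauergrowth,LLMSU}: by Poincar\'e duality, the
chain complex of~$M$ is a homotopy retract of a small chain complex.
Homology is monotone under retracts. In contrast, $L^2$-torsion is an
alternating sum, the small complex need not be $L^2$-acyclic, and the
norms of the retraction maps are not under control. The new step is an
estimate for the $L^2$-torsion of a retract that is independent of these
norms (Theorem~\ref{thm:retract}).

\subsection{Stabilisation along finite coverings}

Let $(\Gamma_j)_{j\in\N}$ be a \emph{residual chain} in~$\pi_1(M)$, i.e.,
a descending sequence of finite index normal subgroups with trivial
intersection. Let $M_j\to M$ be the associated coverings and let $d_j$ be
their degrees. We put
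\[ v_R := \lim_{j\to\infty}\frac{\wv{M_j}R}{d_j}; \]
the sequence is non-increasing because cycles lift to coverings.

We fix a smooth triangulation of~$M$ and lift it to all coverings. Let
$\partial_k$ and $\partial_{k,j}$ be the boundary operators
of~$\widetilde M$ and~$M_j$. We write $\ell(\partial_k)$ for the logarithm
of the Fuglede--Kadison determinant and $\ell(\partial_{k,j})$ for the
logarithm of the product of the non-zero singular values. The
\emph{regulator}~$R_k(M_j)$ is the covolume of~$H_k(M_j;\Z)/\tors$ in the
space of harmonic chains. Finally, $\rho^{\mathrm{an}}$ denotes
Ray--Singer torsion for the lift of a fixed metric on~$M$, and
\[ \rho^\Z(M_j) := \sum_k(-1)^k\log|\tors H_k(M_j;\Z)|. \]

The approximation conjectures predict that, after division by~$d_j$, the
determinants converge to their $L^2$-counterparts and that, in the
$L^2$-acyclic case, regulators are negligible and both $\rho^{\mathrm{an}}$
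and $\rho^\Z$ converge to~$\rt(M)$~\cite{luecksurvey,BV}. L\"uck proved
statements of this kind in the presence of circle actions or elementary
amenable normal subgroups~\cite{lueckgrowth}. For arbitrary matrices over
group rings, determinant approximation is false~\cite{kammeyer}. For
manifolds, we show that a single invariant bounds the error in each of
these predictions. This answers Question~\ref{q:B}.

\begin{thm}[approximation defect]\label{thm:approx}
  Let $M$ be an $n$-manifold with a residual chain, and let $k\in\N$. Then
  \[ \ell(\partial_k)-c_n v_\Q
     \leq \liminf_{j\to\infty}\frac{\ell(\partial_{k,j})}{d_j}
     \leq \limsup_{j\to\infty}\frac{\ell(\partial_{k,j})}{d_j}
     \leq \ell(\partial_k). \]
  If $M$ is $L^2$-acyclic, then moreover
  \begin{align*}
    \limsup_{j\to\infty}\frac{|\log R_k(M_j)|}{d_j} &\leq c_n v_\Q,\\
    \limsup_{j\to\infty}\Bigl|\rt(M)-\frac{\rho^{\mathrm{an}}(M_j)}{d_j}\Bigr|
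      &\leq c_n v_\Q,\\
    \limsup_{j\to\infty}\Bigl|\rt(M)-\frac{\rho^{\Z}(M_j)}{d_j}\Bigr|
      &\leq 3c_n v_\Q.
  \end{align*}
\end{thm}

The upper bound by~$\ell(\partial_k)$ in the first line is
classical~\cite[Chapter~13]{lueckbook}.

\begin{cor}\label{cor:approx}
  Let $M$ be an aspherical $n$-manifold with residually finite fundamental
  group. Suppose that $\minvol(M)=0$ or that $M$ has an amenable open cover
  of multiplicity at most~$n$. Then, along every residual chain and in
  every degree~$k$,
  \[ \frac{\ell(\partial_{k,j})}{d_j}\to\ell(\partial_k),\qquad
     \frac{\log R_k(M_j)}{d_j}\to0,\qquad
     \frac{\rho^{\mathrm{an}}(M_j)}{d_j}\to 0=\rt(M). \]
\end{cor}

\subsection{Comparison of coefficients}

Rational coefficients suffice for Theorem~\ref{thm:approx}, but not for
Theorem~\ref{thm:torsion}: there is a $5$-manifold with $v_\Q=0$ and
$\rt=\log2$ (Example~\ref{exa:wu}). The missing information is supplied by
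the $\F_p$-simplicial volumes, which answers Question~\ref{q:C}:

\begin{thm}\label{thm:fp}
  Let $M$ be an $n$-manifold with a residual chain such that $v_{\F_p}=0$
  for all primes~$p$. Then $M$ is $L^2$-acyclic and
  $|\rt(M)|\leq 4c_n v_\Q$.
\end{thm}

Our results have two limitations. First, they do not decide Gromov's
question or L\"uck's conjecture in general: we do not pass from vanishing of
the classical simplicial volume to vanishing of the volumes above, which is
the integral approximation problem~\cite{LMS}. Second, the proof of
Theorem~\ref{thm:torsion} uses the determinant property, and the
determinant conjecture does not hold for all groups~\cite{openai}.

\begin{question}[determinant problem]
  Does Corollary~\ref{cor:volume} hold without the assumption that the
  fundamental group is sofic?
\end{question}

\subsection*{Organisation of this article}

In Section~\ref{sec:small} we turn fundamental cycles into small chain
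complexes. Theorem~\ref{thm:torsion} and Corollary~\ref{cor:volume} are
proved in Section~\ref{sec:torsion}. Section~\ref{sec:stable} treats
finite coverings and contains the proofs of Theorem~\ref{thm:approx},
Corollary~\ref{cor:approx}, and Theorem~\ref{thm:fp}.

\section{Weightless simplicial volumes and small complexes}\label{sec:small}

We recall the parametrised volumes and the necessary facts on determinants.
We then construct the chain complex on which all our estimates are based.

\subsection{Basic definitions}

Let $M$ be an $n$-manifold and let $\Gamma:=\pi_1(M)$. For a left
$\Z\Gamma$-module~$V$ we put
\[ C_*(M;V):=\bigl(C_*^{\mathrm{sing}}(\widetilde M)\otimes_\Z V\bigr)_\Gamma,
   \qquad
   C^*(M;V):=\operatorname{Hom}_{\Z\Gamma}\bigl(C_*^{\mathrm{sing}}(\widetilde M),V\bigr). \]
A \emph{standard $\Gamma$-space}~$\alpha$ is a measure preserving action
of~$\Gamma$ on a standard Borel probability space~$(X,\mu)$. We do not
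require the action to be free.

\begin{defi}[{\cite[Section~4.4]{loeh}}]
  The volume~$\wv M{\alpha;\Z}$ is the infimum of $\sum_i\mu(\supp a_i)$
  over all cycles $\sum_i\sigma_i\otimes a_i\in C_n(M;L^\infty(X,\Z))$ that
  are homologous to an integral fundamental cycle.
\end{defi}

If $X$ is a point, this is~$\wv M\Z$. Using $\int_X|a_i|\,d\mu$ in place
of~$\mu(\supp a_i)$ gives the parametrised simplicial volume~$|M|^\alpha$.
Hence
\begin{equation}\label{eq:weights}
  \wv M{\alpha;\Z}\leq|M|^\alpha.
\end{equation}

\subsection{Determinants}

Let $\Lambda:=L^\infty(X,\Z)\rtimes\Gamma$ be the algebraic crossed
product. It is a $*$-subring of the crossed product von Neumann
algebra~$\mathcal N$, whose trace is
$\sum_\gamma a_\gamma\gamma\mapsto\int_Xa_1\,d\mu$.

A \emph{based module} is a finite sum~$\bigoplus_i\chi_{A_i}\Lambda$ of
right $\Lambda$-modules, where the sets~$A_i\subset X$ are measurable. Its
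completion is a Hilbert $\mathcal N$-module of
dimension~$\sum_i\mu(A_i)$. Homomorphisms between based modules are
matrices over~$\Lambda$. They extend to bounded operators, and their
adjoints are again matrices over~$\Lambda$. Kernels, images, and dimensions
of operators will refer to the completions.

For a bounded operator~$T$ between finite-dimensional Hilbert
$\mathcal N$-modules, let $\nu_T$ be the spectral measure of~$|T|$ with
respect to the unnormalised trace. We put
\[ \ell(T):=\int_{(0,\infty)}\log s\,d\nu_T(s),\qquad
   \ell^+(T):=\int_{(1,\infty)}\log s\,d\nu_T(s). \]
For integer matrices we use the same notation, with $\nu_T$ counting
singular values.

\begin{defi}
  The standard $\Gamma$-space~$\alpha$ has the \emph{determinant property}
  if $\ell(T)\geq0$ for every matrix~$T$ over~$\Lambda$.
\end{defi}

For free actions, this is the measure-theoretic determinant conjecture of
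L\"uck, Sauer, and Wegner~\cite{LSW}. If $\Gamma$ is sofic, then the
one-point space~\cite{elekszabo} and the Bernoulli
shift~$\{0,1\}^\Gamma$~\cite{eleklippner} have the determinant property.

Suppose that $\alpha$ has the determinant property and that
$(C,\partial)$ is a finite complex of based modules. If $C$ is
$L^2$-acyclic, its $L^2$-torsion is
\[ \rho(C):=\sum_k(-1)^{k+1}\ell(\partial_k). \]
We write $C(M;\Lambda)$ for the simplicial chain complex
of~$\widetilde M$ with scalars extended from~$\Z\Gamma$ to~$\Lambda$. The
inclusion~$\Z\Gamma\subset\Lambda$ preserves traces. Hence this complex has
the $L^2$-Betti numbers of~$M$, and in the acyclic case
$\rho(C(M;\Lambda))=\rt(M)$.

\begin{lem}\label{lem:jensen}
  If the domain of~$T$ has dimension~$d$ and $\tr(T^*T)\leq q^2d$ with
  $q\geq0$, then $\ell(T)\leq\ell^+(T)\leq d\cdot\log(q+1)$.
\end{lem}
\begin{proof}
  We have $\max(\log s,0)\leq\frac12\log(1+s^2)$. By Jensen's inequality,
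  $\ell^+(T)\leq\frac d2\log(1+q^2)\leq d\log(q+1)$.
\end{proof}

\subsection{The support complex}

The following is the chain level form of the Poincar\'e duality argument
in~\cite{schmidt,FLPS,loeh}.

\begin{prop}\label{prop:support}
  Let $N\geq1$ be an integer, and let
  $z=\sum_i\sigma_i\otimes a_i\in C_n(M;L^\infty(X,\Z))$ be a cycle that is
  homologous to $N$ times an integral fundamental cycle. Put
  $m:=\sum_i\mu(\supp a_i)$ and $C:=C(M;\Lambda)$. Then there are a
  complex~$(D,\delta)$ of based modules in degrees~$0,\dots,n$, chain maps
  $f\colon C\to D$ and $g\colon D\to C$, and a map~$h\colon C_*\to C_{*+1}$,
  all $\Lambda$-linear, such that
  \begin{equation}\label{eq:retract}
    N\cdot\id_C-gf=\partial h+h\partial
  \end{equation}
  and
  \[ \dim D_k\leq\binom{n+1}{k+1}\cdot m,\qquad
     \tr(\delta_k^*\delta_k)\leq(k+1)^2\cdot\dim D_k. \]
  If $X$ is a point, then $D$ is free over~$\Z\Gamma$, and the boundary of
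  each basis element in degree~$k\geq1$ is a signed sum of $k+1$ translates
  of basis elements.
\end{prop}
\begin{proof}
  Let $S_*:=C_*(M;\Lambda)$ and $S^*:=C^*(M;\Lambda)$, where $\Gamma$ acts
  on~$\Lambda$ by left multiplication. These are complexes of right
  $\Lambda$-modules. The multiplication
  $L^\infty(X,\Z)\otimes\Lambda\to\Lambda$ is equivariant for the diagonal
  action and is right $\Lambda$-linear. Thus the cap product with~$z$ is a
  $\Lambda$-chain map~$S^{n-*}\to S_*$. On a cochain~$\varphi$ of
  degree~$n-k$, it is given by
  \[ \varphi\cap z=\pm\sum_i\sigma_i'\otimes a_i\,\varphi(\sigma_i''), \]
  where $\sigma_i'$ is the front $k$-face and $\sigma_i''$ is the back
  $(n-k)$-face of~$\sigma_i$.

  Let $D_k\subset S_k$ be the submodule generated by the elements
  $\tau\otimes\chi_{\supp a_i}$, where $\tau$ runs through the $k$-faces
  of~$\sigma_i$. Then $D$ is a subcomplex, and it contains the image of the
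  cap product with~$z$.

  Choose representatives of the $\Gamma$-orbits of singular simplices. We have
  \[ \gamma\tau\otimes\chi_A\Lambda=\tau\otimes\chi_{\gamma^{-1}A}\Lambda
     \qquad\text{and}\qquad
     \chi_A\Lambda+\chi_B\Lambda=\chi_{A\cup B}\Lambda. \]
  Hence $D_k=\bigoplus_\tau\tau\otimes\chi_{A_\tau}\Lambda$ is a based
  module, and $\sum_\tau\mu(A_\tau)\leq\binom{n+1}{k+1}m$. The boundary
  of~$\tau\otimes\chi_{A_\tau}$ is a sum of at most $k+1$ vectors of
  $L^2$-norm~$\mu(A_\tau)^{1/2}$. Summing the squared norms over~$\tau$
  gives the trace estimate. The last assertion is clear from this
  description.

  By Poincar\'e duality, the cap product with an integral fundamental
  cycle is a chain homotopy equivalence~$S^{n-*}\to S_*$. Let $u$ be a
  homotopy inverse. Let $\iota\colon C\to S_*$ and $r\colon S_*\to C$ be
  mutually inverse homotopy equivalences. We put
  \[ f:=(\,\cdot\,\cap z)\circ u\circ\iota,\qquad g:=r|_D. \]
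  Homologous cycles induce homotopic cap product maps. Therefore $gf$ is
  homotopic to~$N\cdot\id_C$.
\end{proof}

The binomial coefficients~$\binom{n+1}{k+1}$ with $k$ of a fixed parity add
up to at most~$2^n$. So Lemma~\ref{lem:jensen} gives
\begin{equation}\label{eq:size}
  \sum_{k\text{ even}}\ell^+(\delta_k)\leq c_nm,\qquad
  \sum_{k\text{ odd}}\ell^+(\delta_k)\leq c_nm.
\end{equation}

\begin{rem}\label{rem:betti}
  By~\eqref{eq:retract}, the map~$f$ is injective on reduced
  $L^2$-homology. Thus $b_k^{(2)}(M)\leq\dim D_k$, and $M$ is
  $L^2$-acyclic whenever $\wv M{\alpha;\Z}=0$. Since $L^2$-Betti numbers are
  multiplicative under finite coverings, the same holds if~$\swv M\Z=0$.
\end{rem}

\section{The $L^2$-torsion estimate}\label{sec:torsion}

The idea is to write down a chain contraction of~$C$ whose only
denominators come from the differential of~$D$. Clearing these denominators
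by a Schur complement produces a matrix over~$\Lambda$, to which the
determinant property applies.

\subsection{Log-integrable operators}

We embed $\mathcal N$ into a $\mathrm{II}_1$-factor, preserving the trace.
This changes neither dimensions nor determinants, and modules of equal
dimension become isometrically isomorphic.

We use the following facts, due to Haagerup and
Schultz~\cite[Section~2]{HS}. The affiliated operators~$T$ with
$\ell^+(T)<\infty$, called \emph{log-integrable}, are closed under sums,
products, and adjoints. Call such an operator \emph{regular} if it is
injective, has dense image, and satisfies~$\ell(T)>-\infty$. Then:
\begin{itemize}
\item Products, inverses, and adjoints of regular operators are regular, and
  \[ \ell(ST)=\ell(S)+\ell(T),\quad \ell(T^{-1})=-\ell(T),\quad
     \ell(T^*)=\ell(T). \]
\item A block triangular matrix with log-integrable entries and regular
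  diagonal blocks is regular, and its value under~$\ell$ is the sum of the
  values of the diagonal blocks.
\end{itemize}

If $T$ is bounded and $\ell(T)>-\infty$, then $T$ restricts to a regular
operator $T_0\colon(\ker T)^\perp\to\overline{\im T}$ with
$\ell(T_0)=\ell(T)$. We write $T^+$ for the orthogonal projection
onto~$\overline{\im T}$ followed by~$T_0^{-1}$. This operator is
log-integrable, and $TT^+$ is the orthogonal projection
onto~$\overline{\im T}$.

\subsection{Torsion of homotopy retracts}

\begin{thm}[retract estimate]\label{thm:retract}
  Let $\alpha$ have the determinant property. Let $(C,\partial)$ and
  $(D,\delta)$ be finite complexes of based modules in non-negative
  degrees, and suppose that $C$ is $L^2$-acyclic. If there are
  $\Lambda$-chain maps $f\colon C\to D$ and $g\colon D\to C$ with
  $gf\simeq\id_C$ over~$\Lambda$, then
  \[ -3\sum_{k\text{ even}}\ell(\delta_k)\;\leq\;\rho(C)\;\leq\;
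     3\sum_{k\text{ odd}}\ell(\delta_k). \]
\end{thm}
\begin{proof}
  Choose a $\Lambda$-linear map~$h$ with $\id_C-gf=\partial h+h\partial$.
  By the determinant property, $\partial^+$ and $\delta^+$ are
  log-integrable. We consider the operator
  \[ \kappa:=h+g\,\delta^+f\colon C_*\longrightarrow C_{*+1}. \]

  \emph{Step 1: $\kappa$ fills cycles.}
  Let $Z_k:=\ker\partial_k$ and $W_k:=Z_k^\perp$, and let $P$ be the
  orthogonal projection onto~$\bigoplus_kZ_k$. Acyclicity means that
  $P=\partial\partial^+$. Hence $fP=\delta f\partial^+$, and
  $\delta\delta^+\delta=\delta$ gives $\delta\delta^+fP=fP$. It follows that
  \begin{equation}\label{eq:fill}
    \partial\kappa P=(\partial h+g\,\delta\delta^+f)P=(\partial h+gf)P
    =(\id_C-h\partial)P=P.
  \end{equation}

  \emph{Step 2: $\kappa$ computes the torsion.}
  The differential restricts to regular operators
  $b_k\colon W_k\to Z_{k-1}$ with $\ell(b_k)=\ell(\partial_k)$.
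  By~\eqref{eq:fill}, the component~$Z_k\to W_{k+1}$ of~$\kappa$
  is~$b_{k+1}^{-1}$. We decompose
  \begin{align*}
    C_\od&=W_1\oplus Z_1\oplus W_3\oplus Z_3\oplus\cdots,\\
    C_\ev&=Z_0\oplus W_2\oplus Z_2\oplus W_4\oplus\cdots.
  \end{align*}
  The operator~$\partial+\kappa$ maps $W_k$ to
  $Z_{k-1}\oplus W_{k+1}\oplus Z_{k+1}$, and it maps $Z_k$ to
  $W_{k+1}\oplus Z_{k+1}$. Therefore
  $\partial+\kappa\colon C_\od\to C_\ev$ is block triangular with diagonal
  blocks $b_1,b_2^{-1},b_3,b_4^{-1},\dots$. So it is regular, and
  \begin{equation}\label{eq:rho}
    \ell(\partial+\kappa\colon C_\od\to C_\ev)=\rho(C).
  \end{equation}

  \emph{Step 3: clearing denominators.}
  In this step, $\delta$ denotes the differential~$D_\ev\to D_\od$. The
  block matrix
  \[ B:=\begin{pmatrix}\delta^*\delta\delta^*&-\delta^*f\\
          g\,\delta^*&\partial+h\end{pmatrix}
     \colon D_\od\oplus C_\od\longrightarrow D_\ev\oplus C_\ev \]
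  has entries in~$\Lambda$. Thus $\ell(B)\geq0$.

  Put $I:=\overline{\im\delta}$ and $J:=\overline{\im\delta^*}$. The first
  column of~$B$ vanishes on~$I^\perp$, and the first row takes values
  in~$J$. Hence $\ell(B)=\ell(B')$, where
  $B'\colon I\oplus C_\od\to J\oplus C_\ev$ is the restriction of~$B$.

  The upper left block of~$B'$ is the regular operator
  $E:=\delta_0^*\delta_0\delta_0^*$, where $\delta_0\colon J\to I$ is the
  restriction of~$\delta$. We have $\ell(E)=3\ell(\delta)$ and
  $\delta^*E^{-1}\delta^*=\delta^+$. Consequently,
  \[ B'=\begin{pmatrix}1&0\\ g\,\delta^*E^{-1}&1\end{pmatrix}
        \begin{pmatrix}E&-\delta^*f\\0&\partial+\kappa\end{pmatrix}. \]
  Both factors are regular. Using~\eqref{eq:rho}, we obtain
  \[ 0\leq\ell(B)=3\sum_{k\text{ even}}\ell(\delta_k)+\rho(C). \]
  This is the lower estimate.

  For the upper estimate, we interchange the two parities. The operator
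  $\partial+\kappa\colon C_\ev\to C_\od$ is block triangular with diagonal
  blocks $b_1^{-1},b_2,b_3^{-1},\dots$, so its value under~$\ell$
  is~$-\rho(C)$. Step~3 then gives
  $0\leq3\sum_{k\text{ odd}}\ell(\delta_k)-\rho(C)$.
\end{proof}

\subsection{Application to manifolds}

\begin{proof}[Proof of Theorem~\ref{thm:torsion}]
  We start with the second part. Let $z$ be a cycle as in the definition
  of~$\wv M{\alpha;\Z}$, and apply Proposition~\ref{prop:support}
  with~$N=1$. Theorem~\ref{thm:retract} and~\eqref{eq:size} show that
  $|\rt(M)|\leq3c_nm$. It remains to take the infimum over~$z$.

  For the first part, let $M'\to M$ be a connected $d$-sheeted covering.
  Then $M'$ is $L^2$-acyclic, $\pi_1(M')$ is sofic, and
  $\rt(M')=d\cdot\rt(M)$~\cite[Theorem~3.96]{lueckbook}. The second part,
  applied to~$M'$ and the one-point space, gives
  $d\cdot|\rt(M)|\leq3c_n\wv{M'}\Z$.
\end{proof}

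We use two known estimates. Let $M$ be an aspherical $n$-manifold and let
$\alpha$ be \emph{any} essentially free standard $\pi_1(M)$-space.
\begin{enumerate}
  \renewcommand{\theenumi}{(\roman{enumi})}
  \renewcommand{\labelenumi}{\theenumi}
\item\label{i:BS} If all unit balls in~$(\widetilde M,\widetilde g)$ have
  volume at most~$V$, then $|M|^\alpha\leq C'(n,V)\cdot\vol(M,g)$, where
  $C'(n,V)$ depends only on $n$ and~$V$~\cite[Theorem~1.5]{braunsauer}.
\item\label{i:LMS} If $M$ has an amenable open cover of multiplicity at
  most~$n$, then $|M|^\alpha=0$~\cite[Theorem~1.2]{LMS}.
\end{enumerate}
By the Bishop--Gromov inequality, \ref{i:BS} applies with a dimensional
constant~$V$ to all metrics whose sectional curvature lies in~$[-1,1]$.
So $|M|^\alpha$ is at most a dimensional constant times~$\minvol(M)$.

\begin{proof}[Proof of Corollary~\ref{cor:volume}]
  The group~$\Gamma=\pi_1(M)$ is infinite and sofic. Hence its Bernoulli
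  shift~$\alpha$ is essentially free and has the determinant property. Both
  parts now follow from Theorem~\ref{thm:torsion}, the
  inequality~\eqref{eq:weights}, Remark~\ref{rem:betti}, and the estimates
  \ref{i:BS} and~\ref{i:LMS}.
\end{proof}

\section{Stabilisation along finite coverings}\label{sec:stable}

We now apply the support complex of a rational fundamental cycle to a
tower of finite coverings. The norms of the retraction maps are fixed along
the tower, and we will see that they only affect terms of lower order.

\subsection{Translation to lattices}

Let $(C,\partial)$ be a finite complex of finitely generated free
$\Z$-modules with chosen bases, which we declare to be orthonormal. Let
$Z_k$ be the lattice of cycles, and let $\overline B_k\subset Z_k$ be the
saturation of the lattice of boundaries. We write $t_k:=|\tors H_k(C)|$ and
$R_k:=\covol(Z_k/\overline B_k)$, where the quotient carries the quotient
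metric.

Every sublattice of~$\Z^r$ has covolume at least~$1$, because its Gram
determinant is a positive integer. A saturated sublattice of~$\Z^r$ and its
quotient have reciprocal covolumes. Applying the latter fact to the
isomorphism~$C_{k+1}/Z_{k+1}\to\im\partial_{k+1}$ gives
\begin{equation}\label{eq:lattice}
  e^{\ell(\partial_{k+1})}=t_k\cdot\covol(\overline B_k)\cdot\covol(Z_{k+1}).
\end{equation}
In particular, each of the three factors lies between $1$
and~$e^{\ell(\partial_{k+1})}$. As
$\covol(\overline B_k)=\covol(Z_k)/R_k$, taking the alternating sum
of the logarithms yields the classical formula~\cite{BV,lueckgrowth}
\begin{equation}\label{eq:classical}
  \rho(C):=\sum_k(-1)^{k+1}\ell(\partial_k)=\sum_k(-1)^k(\log t_k-\log R_k).
\end{equation}

\subsection{Small singular values and regulators}

In the next three lemmas, $(C,\partial)$ and $(D,\delta)$ are complexes of
this kind. We assume that there are integral maps $f$, $g$, $h$ and an
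integer~$N\geq1$ satisfying~\eqref{eq:retract}, where $f$ and $g$ are chain
maps. We also fix~$K\geq1$ such that $f$, $g$, and $h$ have operator norm at
most~$K$.

The first lemma combines the spectral comparison argument of Gromov and
Shubin~\cite{gromovshubin} with the integrality of~$D$.

\begin{lem}[small singular values]\label{lem:small}
  Let $0<\varepsilon\leq1/(2K^2)$. Then
  \[ \sum_{0<s\leq\varepsilon}\log(\varepsilon/s)\leq\ell^+(\delta_k), \]
  where $s$ runs through the singular values of~$\partial_k$, with
  multiplicity.
\end{lem}
\begin{proof}
  Let $F(\lambda)$ and $G(\lambda)$ be the numbers of singular values of
  $\partial_k$ and~$\delta_k$, respectively, that lie in~$(0,\lambda]$. Fix
  $\lambda\leq\varepsilon$. Let $V\subset(\ker\partial_k)^\perp$ be the
  $F(\lambda)$-dimensional real subspace spanned by the corresponding
  singular vectors of~$\partial_k$. Let $Q$ be the orthogonal projection
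  onto~$(\ker\delta_k)^\perp$.

  For $x\in V$, equation~\eqref{eq:retract} shows that $Nx$ and
  $gQfx+h\partial x$ differ by a cycle. Since $x$ is orthogonal to all
  cycles,
  \[ \|x\|\leq N\|x\|\leq K\|Qfx\|+K\lambda\|x\|. \]
  As $K\lambda\leq1/2$, we obtain $\|x\|\leq2K\|Qfx\|$. So $Qf$ is injective
  on~$V$, and
  \[ \|\delta Qfx\|=\|f\partial x\|\leq K\lambda\|x\|\leq2K^2\lambda\|Qfx\|. \]
  The min-max principle on~$(\ker\delta_k)^\perp$ gives
  $F(\lambda)\leq G(2K^2\lambda)$. Therefore
  \[ \sum_{0<s\leq\varepsilon}\log(\varepsilon/s)
     =\int_0^\varepsilon F(\lambda)\frac{d\lambda}\lambda
     \leq\int_0^1G(\lambda)\frac{d\lambda}\lambda
     =\ell^+(\delta_k)-\ell(\delta_k). \]
  Finally, $\ell(\delta_k)\geq0$ by~\eqref{eq:lattice}.
\end{proof}

\begin{lem}[regulators]\label{lem:reg}
  Let $b$ be the rank of~$H_k(C)$. Then
  \[ -\ell(\delta_{k+1})-b\log K\leq\log R_k(C)\leq\ell(\delta_k)+b\log K. \]
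\end{lem}
\begin{proof}
  Since $g_*f_*=N\cdot\id$ on homology, $f_*$ embeds $H_k(C)/\tors$ as a
  sublattice~$L$ of~$H_k(D)/\tors$. The map~$f_*$ has norm at most~$K$ for
  the quotient metrics. Thus $\covol(L)\leq K^b\cdot R_k(C)$.

  The preimage of~$L$ in~$Z_k(D)$ is a sublattice of~$D_k$, and its covolume
  is $\covol(L)\cdot\covol(\overline B_k(D))$. This number is at least~$1$.
  By~\eqref{eq:lattice}, $\covol(L)\geq e^{-\ell(\delta_{k+1})}$, which
  proves the lower estimate.

  For the upper estimate, we apply the same argument to the dual complexes
  and the transpose of~$g$. The lattice~$H^k(C)/\tors$ is dual
  to~$H_k(C)/\tors$, so it has covolume~$1/R_k(C)$. The coboundaries of~$D$
  in degree~$k$ are the image of the transpose of~$\delta_k$. Hence
  $-\log R_k(C)\geq-\ell(\delta_k)-b\log K$.
\end{proof}

\begin{lem}[torsion]\label{lem:tors}
  We have
  \[ \log t_k(C)\leq\ell(\delta_{k+1})
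     +\log N\cdot\sum_{p\mid N}\dim_{\F_p}H_k(C\otimes\F_p), \]
  where $p$ runs through the prime divisors of~$N$.
\end{lem}
\begin{proof}
  The kernel of $f_*\colon\tors H_k(C)\to\tors H_k(D)$ is annihilated
  by~$N$. Its $p$-primary part is a sum of at most
  $\dim_{\F_p}H_k(C\otimes\F_p)$ cyclic groups, each of order at most~$N$.
  The target has order at most~$e^{\ell(\delta_{k+1})}$,
  by~\eqref{eq:lattice}.
\end{proof}

\subsection{The approximation defect}\label{subsec:defect}

Let $M$ be an $n$-manifold with a residual chain. We fix~$i\in\N$ and put
$w:=\wv{M_i}\Q/d_i$. Choose a $\Q$-fundamental cycle of~$M_i$ with $wd_i$
simplices. For some integer~$N\geq1$, its $N$-fold multiple is an integral
cycle representing~$N\cdot[M_i]$.

We apply Proposition~\ref{prop:support} to~$M_i$ and the one-point space.
For $j\geq i$, we tensor the result over~$\Z\Gamma_i$
with~$\Z[\Gamma_i/\Gamma_j]$. This gives complexes~$(D(j),\delta_{*,j})$ that
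are related to the simplicial chain complexes of the~$M_j$
by~\eqref{eq:retract}. The maps $f$, $g$, $h$ come from fixed matrices
over~$\Z\Gamma_i$. So their norms are bounded by a constant~$K\geq1$ that is
independent of~$j$.

The module~$D_k(j)$ has rank at most~$\binom{n+1}{k+1}wd_j$, and the columns
of~$\delta_{k,j}$ have norm at most~$k+1$. As in~\eqref{eq:size}, we obtain
\begin{equation}\label{eq:sizej}
  \sum_{k\text{ even}}\ell^+(\delta_{k,j})\leq c_nwd_j,\qquad
  \sum_{k\text{ odd}}\ell^+(\delta_{k,j})\leq c_nwd_j.
\end{equation}
Below, error terms refer to $j\to\infty$ with $i$ fixed. Since $w\to v_\Q$
as $i\to\infty$, it suffices to prove all estimates with $w$ in place
of~$v_\Q$.

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
  \emph{Determinants.} The normalised spectral measures
  of~$|\partial_{k,j}|$ have uniformly bounded support and converge weakly
  to~$\nu_{\partial_k}$. By L\"uck's approximation theorem, their masses
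  at~$0$ converge as well, and $\ell(\partial_k)$ is
  finite~\cite[Chapter~13]{lueckbook}. For $\varepsilon>0$, we therefore have
  \[ \lim_{j\to\infty}\frac1{d_j}\sum_{s>0}\log\max(s,\varepsilon)
     =\int_{(0,\infty)}\log\max(s,\varepsilon)\,d\nu_{\partial_k}(s), \]
  where $s$ runs through the singular values of~$\partial_{k,j}$ on the
  left. As $\varepsilon\to0$, the right hand side decreases
  to~$\ell(\partial_k)$. Moreover,
  \[ \ell(\partial_{k,j})=\sum_{s>0}\log\max(s,\varepsilon)
     -\sum_{0<s\leq\varepsilon}\log(\varepsilon/s). \]
  For $\varepsilon\leq1/(2K^2)$, the last sum lies between $0$
  and~$\ell^+(\delta_{k,j})$ by Lemma~\ref{lem:small}. It follows that
  \begin{equation}\label{eq:defect}
    -o(d_j)\leq d_j\cdot\ell(\partial_k)-\ell(\partial_{k,j})
    \leq\ell^+(\delta_{k,j})+o(d_j).
  \end{equation}
  Together with~\eqref{eq:sizej}, this proves the first assertion.

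  \emph{Regulators.} From now on, let $M$ be $L^2$-acyclic. Then
  $b_k(M_j)=o(d_j)$ for all~$k$, by L\"uck's theorem.
  Lemma~\ref{lem:reg} and~\eqref{eq:sizej} give
  $|\log R_k(M_j)|\leq c_nwd_j+o(d_j)$, as claimed. They also give
  \begin{equation}\label{eq:regsum}
    \Bigl|\sum_k(-1)^k\log R_k(M_j)\Bigr|\leq2c_nwd_j+o(d_j),
  \end{equation}
  because each of the two one-sided bounds involves the differentials of
  only one parity, each of them at most twice.

  \emph{Torsion in homology.} Let $\rho(M_j)$ be the torsion of the
  simplicial chain complex of~$M_j$. The alternating sum
  of~\eqref{eq:defect}, combined with~\eqref{eq:sizej}, shows that
  \begin{equation}\label{eq:comb}
    |d_j\cdot\rt(M)-\rho(M_j)|\leq c_nwd_j+o(d_j).
  \end{equation}
  The estimate for~$\rho^\Z$ follows from \eqref{eq:classical},
  \eqref{eq:regsum}, and~\eqref{eq:comb}.

  \emph{Analytic torsion.} We normalise $\rho^{\mathrm{an}}$ as
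  in~\cite{luecksurvey}. By the Cheeger--M\"uller theorem,
  $\rho^{\mathrm{an}}(M_j)$ is the right hand side of~\eqref{eq:classical},
  with the regulators computed using harmonic forms instead of harmonic
  chains.

  The two resulting norms on~$H^k(M_j;\R)$ agree up to a factor that is
  independent of~$j$. Indeed, the Whitney map is bounded uniformly in~$j$,
  and by local elliptic estimates so is the integration of harmonic forms
  over simplices. These maps induce mutually inverse isomorphisms on
  cohomology. Hence the logarithms of the two regulators differ
  by~$O(b_k(M_j))$. Thus $\rho^{\mathrm{an}}(M_j)=\rho(M_j)+o(d_j)$,
  and~\eqref{eq:comb} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:approx}]
  Let $\alpha$ be the translation action of~$\Gamma=\pi_1(M)$
  on~$\varprojlim_j\Gamma/\Gamma_j$. It is free, and
  $|M|^\alpha=\lim_j\|M_j\|_\Z/d_j$, where $\|\cdot\|_\Z$ denotes integral
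  simplicial volume~\cite[Theorem~2.6]{FLPS}. So the estimates \ref{i:BS}
  and~\ref{i:LMS} give $v_\Q\leq|M|^\alpha=0$. By
  Corollary~\ref{cor:volume}, $M$ is $L^2$-acyclic and $\rt(M)=0$. Now apply
  Theorem~\ref{thm:approx}.
\end{proof}

\subsection{The role of the primes}

\begin{proof}[Proof of Theorem~\ref{thm:fp}]
  For every prime~$p$, we have
  $b_k(M_j;\F_p)\leq\wv{M_j}{\F_p}=o(d_j)$~\cite[Proposition~2.6]{loeh}.
  In particular, the rational Betti numbers are~$o(d_j)$, and so $M$ is
  $L^2$-acyclic.

  We use the complexes of Section~\ref{subsec:defect}. The integer~$N$ does
  not depend on~$j$. Hence Lemma~\ref{lem:tors} gives
  \[ 0\leq\log|\tors H_k(M_j;\Z)|\leq\ell(\delta_{k+1,j})+o(d_j). \]
  By~\eqref{eq:sizej}, $|\rho^\Z(M_j)|\leq c_nwd_j+o(d_j)$. Letting
  $i\to\infty$, we obtain $\limsup_j|\rho^\Z(M_j)|/d_j\leq c_nv_\Q$. The
  claim follows from the last estimate of Theorem~\ref{thm:approx}.
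\end{proof}

The hypothesis on the primes cannot be omitted, and the limit in
Theorem~\ref{thm:approx} can be non-zero even if~$v_\Q=0$:

\begin{exa}\label{exa:wu}
  Let $W:=\mathrm{SU}(3)/\mathrm{SO}(3)$ be the Wu manifold. It is a simply
  connected rational homology $5$-sphere, and its only torsion in homology
  is $H_2(W;\Z)\cong\Z/2$. Let $M:=(S^1\times S^4)\mathbin\#W$. The
  $d$-sheeted cyclic covering of~$M$ is the connected sum of
  $S^1\times S^4$ with $d$ copies of~$W$. Hence $M$ is $L^2$-acyclic, and
  $\rho^\Z(M_j)=d_j\log2$ along every residual chain.

  Let $W_0$ be the complement of an open ball in~$W$. This space is simply
  connected and has finite reduced homology, so its homotopy groups are
  finite. Choose $q\geq1$ such that $q$ times the boundary sphere is
  null-homotopic in~$W_0$.

  Let $\varphi$ be the self-map of~$S^1\times S^4$ given by the identity
  on~$S^1$ and the suspension of a degree~$q$ self-map of~$S^3$. The product
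  of an arc with a polar cap is a ball~$B$ with $\varphi^{-1}(B)=B$, and
  $\varphi$ has degree~$q$ on~$\partial B$. Replacing $\varphi|_B$ by a
  null-homotopy in~$W_0$, we obtain a map~$S^1\times S^4\to M$ of degree~$q$
  that induces an isomorphism of fundamental groups.

  This map lifts to maps~$S^1\times S^4\to M_j$ of degree~$q$. By degree
  monotonicity~\cite[Proposition~2.3]{loeh},
  $\wv{M_j}\Q\leq\wv{S^1\times S^4}\Q$ for all~$j$. Thus $v_\Q=0$, while
  Theorem~\ref{thm:approx} gives $\rt(M)=\log2$.
\end{exa}

\end{document}
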